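\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{pt}[equation]{}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathscr S}\newcommand{\cU}{\mathscr U}\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}\newcommand{\cM}{\mathscr M}\newcommand{\cP}{\mathscr P}
\newcommand{\MB}{M_{\mathrm B}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sX}{\mathsf X}\newcommand{\sY}{\mathsf Y}\newcommand{\sZ}{\mathsf Z}
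\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ord}{ord}

\title{Character varieties as limits of compact hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $\GL_n$-character variety of a compact Riemann surface, in every genus $g\geq2$, rank and degree, is the open stratum of a component in a maximal degeneration of moduli spaces of sheaves on K3 surfaces. This is the Betti counterpart of the Donagi--Ein--Lazarsfeld degeneration. It was known only in genus one, and only up to crepant birational equivalence. The smooth character varieties match one to one the monodromy types of maximal cusps of hyper-K\"ahler manifolds of $\mathrm{K3}^{[m]}$-type.
\end{abstract}
\maketitle

\section{Introduction}
The moduli spaces of non-abelian Hodge theory are non-compact symplectic varieties. One way to study them is to exhibit them as limits of compact ones. This has been possible for Higgs bundles for about thirty years. Here we do it for representations of surface groups.

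\subsection{Degenerations and the P=W conjectures}
Fix $g\geq2$, $n\geq1$ and $d\in\Z$, and set $\zeta=e^{2\pi i d/n}$. For $G=\GL_n$ or $\SL_n$, the character variety of degree $d$ is
\[
\MB^d(g,G)=\Big\{(A_1,B_1,\dots,A_g,B_g)\in G^{2g}\ \Big|\ \prod_{j=1}^g[A_j,B_j]=\zeta\Big\}\big/\!\!\big/\, G .
\]
We abbreviate $\MB=\MB^d(g,\GL_n)$. Its dimension is $2m$, where $m=n^2(g-1)+1$.

Donagi, Ein and Lazarsfeld \cite{DEL} degenerated moduli spaces of sheaves on a K3 surface to a compactification of the Dolbeault moduli space. The variant for abelian surfaces underlies the proof of the cohomological P=W conjecture in genus two \cite{dCMS}. On a compact hyper-K\"ahler manifold, the perverse filtration of a Lagrangian fibration equals the weight filtration of a maximal degeneration \cite{HLSY}. It is therefore natural to look for $\MB$ in maximal degenerations.

Mauri, Mazzon and Stevenson raised this problem in \cite[\S1.5]{MMS}. They observed that if a dlt compactification of $\MB$ is a component of such a degeneration, then the geometric P=W conjecture becomes tied to the topology of dual complexes of hyper-K\"ahler degenerations. In genus one, where the character variety is a symmetric product, they found a component crepant birational to a compactification \cite[Theorem G]{MMS}.

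Huang and Su have since proved the geometric P=W conjecture, and the existence of dlt log Calabi--Yau (logCY) compactifications with spherical dual complex \cite{HSa,HSb}. They do not use compact hyper-K\"ahler manifolds, and to our knowledge no Betti degeneration was known for $g,n\geq2$. The degenerations studied in \cite{BM,ST} are built from Hilbert schemes of points.

\subsection{The Betti degeneration in arbitrary genus}
Our main result solves the problem for $\GL_n$, with an isomorphism in place of a birational equivalence. The terminology is recalled in \S\ref{s:prelim}.

\begin{mainthm}[\S\ref{s:mmp}]\label{A}
For all $g\geq2$, $n\geq 1$ and $d\in\Z$, there are a maximal good minimal dlt degeneration $\cX\to(T,0)$ and a component $\Delta$ of $\cX_0$, of multiplicity one, with the following properties.
\begin{enumerate}
\item For $t\neq0$, the fibre $\cX_t$ is a moduli space of semistable sheaves on a K3 surface. If $\gcd(n,d)=1$, it is a hyper-K\"ahler manifold of $\mathrm{K3}^{[m]}$-type.
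\item The complement in $\Delta$ of the other components of $\cX_0$ is isomorphic to $\MB$, and $(\Delta,\Diff^*_\Delta(\cX_{0,\red}))$ is a dlt logCY compactification of $\MB$.
\item The suitably normalised symplectic forms of the $\cX_t$ specialise to the Goldman form of $\MB$.
\end{enumerate}
The same family over $T\setminus0$ also has a flat projective model whose special fibre is an integral compactification of $\MB$.
\end{mainthm}

In particular, the dual boundary complex of $\MB$ is the link of a vertex in the dual complex of $\cX_0$, as envisaged in \cite{MMS}. The proof does not rely on \cite{HSa,HSb}.

\subsection{Character varieties and cusps}
A maximal degeneration of hyper-K\"ahler manifolds determines, up to sign, a primitive isotropic class $\ell\in H^2(\cX_t,\Z)$, which spans the lowest step of the limit weight filtration. We say that two degenerations have the same \emph{cusp type} if a parallel transport operator matches their classes $\pm\ell$. All cusp types of $\mathrm{K3}^{[m]}$-type arise from Theorem \ref{A}.

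\begin{mainthm}[\S\ref{s:cusps}]\label{B}
Fix $m\geq2$. Theorem \ref{A} induces a bijection between
\begin{itemize}
\item the triples $(g,n,\pm d)$ with $n^2(g-1)=m-1$ and $d\in(\Z/n)^\times$;
\item the cusp types of maximal degenerations of $\mathrm{K3}^{[m]}$-type.
\end{itemize}
The rank $n$ is the divisibility of $\ell$ for the Beauville--Bogomolov form.
\end{mainthm}

We also obtain a Betti counterpart of the degeneration used in \cite{dCMS}.

\begin{mainthm}[\S\ref{s:kummer}]\label{C}
If $n\geq2$ and $\gcd(n,d)=1$, then a dlt logCY compactification of $\MB^d(2,\SL_n)$ is a component of a maximal good minimal dlt degeneration of hyper-K\"ahler manifolds of generalised Kummer type.
\end{mainthm}

We do not treat $\SL_n$ in the remaining cases.

\subsection{Local systems as coherent sheaves}
The non-abelian Hodge correspondence turns representations into coherent sheaves transcendentally. The theorems above rest on an algebraic way of doing so.

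\begin{mainthm}[\S\ref{s:sheaves}]\label{D}
There is a polarised K3 surface $S_0$ of type III such that $\MB$ is an open subscheme of a moduli space of semistable sheaves on $S_0$. The same holds for the moduli stacks, and irreducible representations correspond to stable sheaves.
\end{mainthm}

A vector bundle on $S_0$ which is trivial on every component is a local system on the dual complex, and this complex is a sphere. On $g$ components we replace the trivial bundle by a sheaf without cohomology. Such a sheaf is given by two invertible matrices, and its monodromy along the boundary of the component is their commutator. Each replacement thus adds a handle to the sphere. The twist $\zeta$ is produced by a period of $S_0$. Smoothing $S_0$ then deforms $\MB$ into a compact moduli space.

\subsection{Structure of the paper}
After the preliminaries of \S\ref{s:prelim}, we construct $S_0$ in \S\ref{s:surface} and prove Theorem \ref{D} in \S\ref{s:sheaves}. In \S\ref{s:moduli} we study the relative moduli space near $\MB$. In \S\ref{s:mmp} we complete it to a minimal model without enlarging the stratum, which proves Theorem \ref{A}. Theorems \ref{B} and \ref{C} are proved in \S\S\ref{s:cusps}--\ref{s:kummer}.

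\section{Preliminaries: character varieties, sheaves, and models}\label{s:prelim}

\begin{pt}\label{p:char}
We work over $\C$. Let $\mathrm{Rep}\subset\GL_n^{2g}$ be the scheme defined by $\prod[A_j,B_j]=\zeta$. It is reduced and irreducible. The quotient $\MB$ is normal with symplectic, hence canonical Gorenstein, singularities. The irreducible representations form a smooth open subset whose complement has codimension at least two, and is empty if $\gcd(n,d)=1$. See \cite{Sim,HRV,BS} and, for arbitrary $d$, \cite{KS}. Each projection $\mathrm{Rep}\to\GL_n^2$ to a pair $(A_j,B_j)$ is onto, because $g\geq2$ and every element of $\SL_n$ is a commutator.

A \textbf{twisted local system} is a local system, of any rank, on a once punctured surface of genus $g$, with monodromy $\zeta\cdot\mathrm{id}$ at the puncture.
\end{pt}

\begin{pt}\label{p:k3}
Let $S$ be a K3 surface, $v$ a Mukai vector of positive rank with $v^2=2m-2>0$, and $M(v)$ the moduli space of semistable sheaves for a $v$-general polarisation. In Picard rank one every polarisation is $v$-general. We use the following facts \cite{HL,Yos,KLS,PR}.
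\begin{enumerate}
\item $M(v)$ is an irreducible $\Q$-factorial projective variety of dimension $2m$ with symplectic singularities. If $v$ is primitive, it is a manifold of $\mathrm{K3}^{[m]}$-type.
\item The Mukai map is a Hodge isometry $v^\perp\simeq H^2(M(v),\Z)$, compatible with families. So determinant line bundles span $\Pic(M(v))_\Q$.
\item A holomorphic $2$-form $\eta\neq0$ on $S$ defines a symplectic form $\sigma$ on the stable locus, by the Yoneda product and the trace. Up to a universal constant, the class of $\sigma$ is the image of $\eta$ under the Mukai map. By the Fujiki relation,
\begin{equation}\label{e:fujiki}
\int_{M(v)}|\sigma^m|^2=c\,\Big(\int_S|\eta|^2\Big)^m,
\end{equation}
where $c>0$ is constant in families.
\end{enumerate}
\end{pt}

\begin{pt}\label{p:models}
Throughout, $(T,0)$ is a smooth pointed curve with parameter $t$, which we shrink freely around $0$. We follow the conventions on pairs of \cite[\S2, \S5.2]{MMS}. A flat projective family $\cX\to T$ of varieties with trivial canonical class is a \textbf{good minimal dlt degeneration} if $\cX$ is $\Q$-factorial, $(\cX,\cX_{0,\red})$ is dlt, and $K_\cX+\cX_{0,\red}\sim_\Q0$. It is \textbf{maximal} if the dual complex of $\cX_{0,\red}$ has dimension $\dim\cX_t$.

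We need a special case of \cite[Theorem 1.8]{Bir}. Let $(\cY,\mathscr B)$ be a $\Q$-factorial dlt pair, projective over $T$ with connected fibres. Suppose that $K_\cY+\mathscr B\sim_\Q\mathscr E\geq0$, where the support of $\mathscr E$ is a proper subset of $\cY_0$. Then an MMP with scaling over $T$ terminates and contracts $\mathscr E$. It is an isomorphism away from $\mathscr E$, since it contracts only curves negative on $\mathscr E$.
\end{pt}

\section{A degenerate K3 surface with a torsion period}\label{s:surface}

\begin{pt}
Cut each face of an icosahedron into $N^2$ triangles, and call $\Gamma$ the resulting triangulation of the sphere. Let $a$ be its number of edges. All vertices have valence $5$ or $6$. For $N$ large we can choose $g$ pairwise non-adjacent vertices of valence $6$. We call them \textbf{handles}, and we call the other vertices \textbf{plain}.

To a vertex $i$ attach the del Pezzo surface $V_i$ whose degree is the valence of $i$, with an anticanonical cycle $D_i$ of $(-1)$-curves. The components of $D_i$ are the \textbf{sides} of $V_i$, and they span $\Pic(V_i)_\Q$. For each edge of $\Gamma$, glue the two corresponding sides by an isomorphism matching the nodes. The result is an snc surface $S_0$ with dual complex $\Gamma$ and trivial dualising sheaf. For $N=1$ these surfaces appear in \cite{Ste}.
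\end{pt}

\begin{pt}
We recall the period of $S_0$ from \cite{FS}. Let $\Lambda\subset\bigoplus\Pic(V_i)$ consist of the collections whose two degrees on each double curve agree. Given $\lambda\in\Lambda$, choose isomorphisms along the double curves. Their failure to be compatible at the triple points is a class
\[
\psi(\lambda)\in H^2(\Gamma,\C^*)\simeq\C^*,
\]
and $\Pic(S_0)=\ker\psi$. Let $\lambda^{(i)}\in\Lambda$ be the collection equal to $-D_i$ on $V_i$ and to $V_i\cap V_j$ on $V_j$ for $j\neq i$. Let $\Xi$ be the saturated span of these classes. The surface $S_0$ is $d$-semistable if and only if $\psi(\lambda^{(i)})=1$ for all $i$. Finally set
\[
\xi=(\xi_i)\in\Lambda,\qquad \xi_i=\cO_{V_i}(D_i).
\]
Each $\xi_i$ is ample and has degree one on every side.
\end{pt}

\begin{lemma}\label{l:period}
The gluing can be chosen so that $\psi|_\Xi=1$, $\psi(\xi)=\zeta$ and $\ker\psi\subset\Xi_\Q\oplus\Q\xi$.
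\end{lemma}
\begin{proof}
The degrees on the double curves embed $\Lambda$ in $\Z^a$. Rescaling the gluing along a double curve $C$ by $c\in\C^*$ multiplies $\psi(\lambda)$ by $c^{\pm\deg\lambda|_C}$. Since $\C^*$ is divisible, every character of $\Lambda$ occurs as $\psi$.

The class $\lambda^{(i)}$ has degree $-1$ on the edges through $i$, degree $1$ on the edges of the link of $i$, and degree $0$ elsewhere. So the sum of all degrees vanishes on $\Xi$, but not on $\xi$. We may therefore prescribe $\psi$ on $\Xi\oplus\Z\xi$, and take a very general extension to $\Lambda$.
\end{proof}

Fix such a gluing. Then $\xi^{\otimes n}$ is an ample line bundle $H_0$ on $S_0$. A polarised $d$-semistable K3 surface has a polarised semistable smoothing; see \cite[\S5]{FS} and \cite{Ols}. By Artin approximation we may take it over a curve. We obtain a projective family $\cS\to T$ with smooth total space, special fibre $S_0$ and K3 fibres $S_t$ for $t\neq0$. It carries a relatively ample line bundle $H$ extending $H_0$ and a generator $\eta$ of $\omega_{\cS/T}$, and $\cO_\cS(V_i)|_{S_0}=\lambda^{(i)}$.

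Let $e\in H^2(S_t,\Z)$ be the pull-back of a generator of $H^2(\Gamma,\Z)$. It is primitive and spans the lowest step of the limit weight filtration \cite[\S\S1, 4]{FS}.

\begin{lemma}\label{l:pic}
The geometric generic fibre of $\cS\to T$ has Picard rank one. For a suitable sign of $e$, we have $c_1(H)\equiv de \pmod n$ in $H^2(S_t,\Z)$.
\end{lemma}
\begin{proof}
The local monodromy is unipotent and has finite order on the N\'eron--Severi group, so it fixes this group. A multiple of any algebraic class therefore extends to a line bundle over $\C[[t]]$. By Lemma \ref{l:period}, it becomes numerically trivial on $S_0$ after subtracting a rational combination of $H$ and the $V_i$. On the generic fibre the difference has square zero and degree zero, so it vanishes by the Hodge index theorem.

Modulo $n$, the class $c_1(H_0)$ is that of the gerbe of $n$-th roots of $H_0$. The $\xi_i$ are roots on the components, and their \v Cech cocycle is $\psi(\xi)=\zeta\in H^2(\Gamma,\mu_n)$. Pull back to $S_t$.
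\end{proof}

\section{Surface groups and sheaves on $S_0$}\label{s:sheaves}

\subsection{One handle}
Let $\pi\colon V\to\PP^2$ be the blow-up of the three coordinate points, and let $D$ be the hexagon over $xyz=0$. A vector bundle on $D$ which is trivial on each side is the same as a local system on a circle: parallel transport along a side is given by its global sections.

\begin{definition}
A \textbf{handle sheaf} is a coherent sheaf $E$ on $V$ which is locally free near $D$, trivial on each side, and satisfies $H^*(V,E)=0$.
\end{definition}

Given a vector space $U$ and $A,B\in\GL(U)$, define maps $U\to U\oplus U$ by $\sX u=(u,0)$, $\sY u=(0,u)$ and $\sZ=-\sX A-\sY B$. Define $E'$ on $\PP^2$ by
\begin{equation}\label{e:steiner}
0\to U\otimes\cO(-2)\xrightarrow{\ x\sX+y\sY+z\sZ\ }(U\oplus U)\otimes\cO(-1)\to E'\to0 .
\end{equation}

\begin{lemma}\label{l:handle}
The functor $(U,A,B)\mapsto\pi^*E'$ is an exact equivalence onto the category of handle sheaves, also in flat families. The monodromy of $\pi^*E'$ along $D$ is $ABA^{-1}B^{-1}$. The sheaf $\pi^*E'$ is torsion-free, and it is locally free if $A$ and $B$ have no common eigenvector.
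\end{lemma}
\begin{proof}
A handle sheaf of rank $r$ is trivial on the exceptional curves. So it equals $\pi^*E'$, where $E'$ is locally free near $xyz=0$, trivial on the three lines, and has no cohomology. The restriction sequences to a line show that $E'(-1)$ has only a first cohomology group $U$, of dimension $r$, and that $E'(1)$ has only global sections $U'$, of dimension $2r$. By Beilinson's theorem, a complex without cohomology lies in $\langle\cO(-2),\cO(-1)\rangle$. Hence $E'$ is functorially the cokernel of an injection
\[
x\sX+y\sY+z\sZ\colon U\otimes\cO(-2)\to U'\otimes\cO(-1).
\]
These constructions commute with base change.

Such a cokernel is locally free and trivial along $z=0$ if and only if $(\sX,\sY)\colon U\oplus U\to U'$ is invertible. This gives the normal form \eqref{e:steiner}. The same criterion on $x=0$ and $y=0$ says that $A$ and $B$ are invertible. Conversely, the map in \eqref{e:steiner} drops rank only at the points $[x:y:1]$ where $x-A$ and $y-B$ have a common kernel. These are finitely many, so $E'$ is torsion-free.

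The flat sections on the lines $z=0$, $y=0$ and $x=0$ are, for $u\in U$,
\[
s_z(u)=\frac{\sX u}{y}=-\frac{\sY u}{x},\qquad
s_y(u)=\frac{\sZ u}{x}=-\frac{\sX u}{z},\qquad
s_x(u)=\frac{\sY u}{z}=-\frac{\sZ u}{y}.
\]
At the three coordinate points, the relation $\sZ=-\sX A-\sY B$ gives
\[
s_y(u)=s_z(Bu),\qquad s_y(Au)=s_x(Bu),\qquad s_x(u)=s_z(Au).
\]
Transport through the lines in the order $z,y,x,z$ is thus $A\circ(BA^{-1})\circ B^{-1}$.
\end{proof}

\subsection{Gluing and stability}

\begin{definition}
A coherent sheaf $F$ on $S_0$ is \textbf{admissible} if it is locally free near the double locus, and $E_i:=F|_{V_i}\otimes\xi_i^{-1}$ is trivial for plain $i$ and a handle sheaf for every handle $i$.
\end{definition}

These conditions are open in flat families and stable under extensions, because $H^1(\cO)$ vanishes on the $V_i$ and on their sides. Let $\mathfrak F$ be the stack of admissible sheaves of rank $n$.

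\begin{prop}\label{p:equiv}
There is an exact equivalence $\rho\mapsto F(\rho)$ from twisted local systems to admissible sheaves. It induces an isomorphism $[\mathrm{Rep}/\GL_n]\simeq\mathfrak F$.
\end{prop}
\begin{proof}
Consider the decomposition of the sphere dual to $\Gamma$. It has a polygon $P_i$ for each $V_i$, an edge for each double curve, and a vertex for each triple point. The bundle $E_i|_{D_i}$ is a local system on $\partial P_i$. For plain $i$, giving $E_i$ amounts to giving a local system on $P_i$. For a handle, by Lemma \ref{l:handle}, it amounts to giving a local system on a one-holed torus with boundary $\partial P_i$. These pieces assemble into a closed surface of genus $g$.

Since $F$ is locally free near the double locus, it is determined by the $F|_{V_i}$ together with isomorphisms along the double curves, compatible at the triple points. Glue the $\xi_i$ along the double curves so that they are compatible at all triple points but one, where the defect is $\psi(\xi)$. Isomorphisms of trivial bundles on $\PP^1$ are constant. So the gluing data of $F$ are identifications of the local systems along the edges, compatible at all vertices but one. At that vertex the monodromy is $\psi(\xi)^{\pm1}$. We fix the identification $H^2(\Gamma,\C^*)\simeq\C^*$ so that the sign is positive. All these steps are functorial and hold over any base scheme.
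\end{proof}

\begin{prop}\label{p:stab}
The sheaf $F=F(\rho)$ is $H_0$-semistable. Its subsheaves with the same reduced Hilbert polynomial are the $F(\rho')$ with $\rho'\subset\rho$. If $\rho$ has rank $n$, then
\begin{equation}\label{e:hilb}
\chi(F\otimes H_0^j)=n(au^2+2-g),\qquad u=1+nj.
\end{equation}
\end{prop}
\begin{proof}
The sheaf $F$ is pure by Lemma \ref{l:handle}. Let $0\neq F'\subset F$. Let $E_i'\otimes\xi_i$ be the saturation of the image of $F'$ in $F|_{V_i}$, and let $r_i$ be its rank. Put $F''=F\cap\bigoplus_iE'_i\otimes\xi_i$. It contains $F'$ and has the same rank on every component, so it suffices to treat $F''$.

\emph{Step 1: degrees.} Let $C$ be a side of $V_i$. At the generic point of $C$, the sheaf $E'_i$ is a subbundle of $E_i$. So $\det E'_i|_C$ maps non-trivially to the trivial bundle $\bigwedge^{r_i}E_i|_C$, and $c_1(E'_i)\cdot C\leq0$. In case of equality this map vanishes nowhere; then $E_i'$ is a subbundle near $C$, trivial on $C$. Summing over the sides gives $c_1(E'_i)\cdot\xi_i\leq0$. The same argument applies to every saturated subsheaf, so $E_i$ is slope semistable of degree zero.

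\emph{Step 2: the linear term.} By Riemann--Roch,
\[
\chi(E'_i\otimes\xi_i^{u})=r_i\,\xi_i^2\,\frac{u^2+u}{2}+u\,c_1(E'_i)\cdot\xi_i+\chi(E'_i),
\]
and $\xi_i^2$ is the valence of $i$. At the generic point of $V_i\cap V_{i'}$, the two subsheaves span a subspace of the fibre of $F$, of dimension $l_{ii'}\geq\max(r_i,r_{i'})$. This is the length of the cokernel of $F''\to\bigoplus E_i'\otimes\xi_i$ at that point. The coefficient of $u$ in $\chi(F''\otimes H_0^j)$ is therefore
\[
\sum_i c_1(E'_i)\cdot\xi_i+\sum_{\text{edges }ii'}\Big(\frac{r_i+r_{i'}}2-l_{ii'}\Big)\leq0 .
\]
It vanishes for $F$ itself. If it is negative, then $F''$ has smaller reduced Hilbert polynomial than $F$.

\emph{Step 3: the constant term.} Suppose that it vanishes. Then all $r_i$ are equal to some $r$, and the $E_i'$ are subbundles near the double locus which are trivial on the double curves and agree there. So $F''$ is locally free near the double locus, with restrictions $E_i'\otimes\xi_i$. For plain $i$, the line bundle $\det E'_i$ is trivial, so $E'_i$ is a trivial subbundle. The Mayer--Vietoris sequence gives
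\[
\chi(F''\otimes H_0^j)=r(au^2+2-g)+\sum_{\text{handles}}\chi(E'_i).
\]
For $F''=F$ this is \eqref{e:hilb}. For a handle, $H^0(E_i')\subset H^0(E_i)=0$. Also $H^2(E_i')=0$ by Serre duality, since $E_i'$ is slope semistable of degree zero. Thus $\chi(E_i')\leq0$, with equality exactly when $E'_i$ is a handle sheaf. This proves semistability, and shows that equality holds exactly when $F'=F''$ is admissible. We conclude by Proposition \ref{p:equiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Proposition \ref{p:stab}, $\mathfrak F$ is open in the stack of semistable sheaves, and the Jordan--H\"older factors of an admissible sheaf are admissible. Since admissibility is stable under extensions, $\mathfrak F$ is a union of $S$-equivalence classes. It is therefore the preimage of an open subscheme of Simpson's moduli space \cite{Sim}. This subscheme is a good moduli space for $[\mathrm{Rep}/\GL_n]$, so it is $\MB$.
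\end{proof}

\begin{remark}[Relation to other work I]
The link between pairs of matrices and sheaves on $\PP^2$ with $c_1=0$ and $c_2$ equal to the rank is classical; see \cite{LB}. The gluing above imitates the fusion of group-valued moment maps \cite{AMM}. Mirror symmetry suggests that a functor as in Proposition \ref{p:equiv} should exist, since a Lagrangian surface of genus $g$ with a local system is an object of a Fukaya category; compare \cite{AS,HK}. We make no use of this.
\end{remark}

\section{The relative moduli space near $\MB$}\label{s:moduli}

Let $\cM\to T$ be the projective relative moduli space of $H$-semistable sheaves with Hilbert polynomial \eqref{e:hilb}. Its formation commutes with base change, so $\MB$ is open in $\cM_0$. By Lemma \ref{l:pic}, the geometric generic fibre is $M(v)$, where
\begin{equation}\label{e:v}
v=\big(n,\ c_1(H),\ n(a+1-g)\big),\qquad H^2=2an^2,\qquad v^2=2m-2 .
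\end{equation}
By the same lemma, $v$ is primitive if $\gcd(n,d)=1$. After shrinking $T$, the polarisation is $v$-general on all fibres $S_t$ with $t\neq0$. Define the open subscheme
\[
\cU=\cM\setminus(\cM_0\setminus\MB).
\]

\subsection{Flatness and the symplectic form}

\begin{prop}\label{p:flat}
The scheme $\cU$ is flat over $T$, normal and $\Q$-factorial.
\end{prop}
\begin{proof}
First, some $F=F(\rho)$ deforms to the generic fibre. For $n=1$ this is clear, since $F$ is $H_0$ twisted by the ideal of $g$ smooth points. For $n\geq2$ and general $\rho$, the sheaf $F$ is stable and locally free, by \ref{p:char} and Lemma \ref{l:handle}. Its determinant is $H_0$. The obstructions to lifting $F$ with determinant $H$ lie in
\[
H^2(S_0,\mathcal End_0F)=H^0(S_0,\mathcal End_0F)^\vee=0 .
\]

Let $\cM'$ be the schematic closure of the generic fibre, and $J$ its ideal. The fibre $\cM'_0$ has pure dimension $2m$ and meets the integral scheme $\MB$, so it contains $\MB$. As $\cM'$ is flat, $J/tJ$ is the ideal of $\cM'_0$ in $\cM_0$. It vanishes on $\MB$, so $J=0$ near $\MB$ by Nakayama's lemma. Hence $\cU$ is flat. It is normal because its fibres are.

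By \ref{p:k3} and Lemma \ref{l:pic}, the rational class group of the generic fibre is spanned by the determinant line bundles of the classes $\sum c_j[H^j]$ with $\sum c_j\chi(F\otimes H^j)=0$. These bundles descend to all of $\cM$, because Jordan--H\"older factors have proportional Hilbert polynomials. The fibres of $\cU\to T$ are integral Cartier divisors, so $\cU$ is $\Q$-factorial.
\end{proof}

The stable locus of $\cU$ is smooth over $T$. The sheaves it parametrises are perfect complexes, since they are locally free near the singularities of $S_0$. So the Yoneda product, the trace and $\eta$ define a relative $2$-form $\sigma$ on this locus. It is non-degenerate by Serre duality, and it is closed on the special fibre by continuity. Thus $\Omega=\sigma^m$ generates $\omega_{\cU/T}$.

\begin{prop}\label{p:form}
The restriction of $\sigma$ to $\MB$ is a non-zero constant multiple of the Goldman form $\omega$. Moreover $\int_{\cU_t}|\Omega|^2\asymp|\log|t||^{2m}$ as $t\to0$.
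\end{prop}
\begin{proof}
Let $\rho$ be irreducible. Admissible sheaves are closed under extensions, so $\Ext^1(\rho,\rho)\simeq\Ext^1(F(\rho),F(\rho))$. On either side, the product of two classes vanishes if and only if the two extensions are the subquotients of an object with a three-step filtration. On either side $\Ext^2$ is a line detected by the trace. So $\sigma$ and $\omega$ define the same orthogonality relation, and $\sigma=f\omega$ for a function $f$. Both forms are closed and $2m\geq4$, so $f$ is constant.

In the local model $xyz=t$ one computes $\int_{S_t}|\eta|^2\asymp|\log|t||^2$. Now apply \eqref{e:fujiki}.
\end{proof}

\subsection{Extending the trace functions}
An affine open subset of a special fibre may carry functions which extend to no Zariski neighbourhood of it. The next result excludes this. It is what will make the open stratum equal to $\MB$, and not larger.

\begin{prop}\label{p:extend}
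After a finite base change, the following hold.
\begin{enumerate}
\item There is an effective divisor $\Theta$ on $\cU$, disjoint from $\MB$ and ample on the generic fibre.
\item Every regular function on $\MB$ extends to a Zariski neighbourhood of $\MB$ in $\cU$.
\end{enumerate}
\end{prop}
Propositions \ref{p:flat} and \ref{p:form} remain valid after such a base change.

\begin{proof}
\emph{Step 1: interpolation.} Fix $k\gg0$. For a sheaf $F$ on a fibre of $\cS$ put
\[
G=F\otimes H^k\otimes\cO_\cS\Big(nk\sum_{\text{handles}}V_i\Big).
\]
If $F$ is admissible, then $G|_{V_i}=E_i\otimes\nu_i$ for fixed line bundles $\nu_i$. For a handle, $\nu_i=\xi_i$. For plain $i$, we have $\nu_i=\xi_i+nk(\xi_i+\sum C)$, where $C$ runs over the sides shared with handles. These sides are disjoint, so $\xi_i+\sum C$ is nef and $\nu_i$ is ample. Let $\delta_C\geq1$ be the degree of $\nu$ on a double curve $C$.

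Choose a finite set $W\subset S_0$ consisting of
\begin{itemize}
\item all triple points;
\item $\delta_C-1$ further points on each double curve $C$;
\item $h^0(K_{V_i}+\nu_i)$ general points on each plain $V_i$.
\end{itemize}
The sheaf $G$ has a filtration with graded pieces $\bigoplus_iE_i\otimes\nu_i(-D_i)$, $\bigoplus_C\cO_C(\delta_C-2)^{\oplus n}$, and the sum of its fibres at the triple points. For a handle, $E_i\otimes\nu_i(-D_i)=E_i$ has no cohomology. Using Kodaira vanishing on the plain components, we find for \emph{every} admissible $F$ that
\begin{equation}\label{e:interp}
H^{>0}(G)=0,\qquad H^0(G)\xrightarrow{\ \sim\ }\bigoplus_{w\in W}G_w .
\end{equation}
After a finite base change, the points of $W$ and the auxiliary points chosen below extend to sections of $\cS\to T$. Then the $G_w$ are vector bundles, and \eqref{e:interp} holds, on a neighbourhood of $\mathfrak F$ in the relative moduli stack.

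\emph{Step 2: the divisor $\Theta$.} On the stack over $\cU$, the cone of $R\Gamma(G)\to R\Gamma(G\otimes^L\cO_W)$ is locally a two-term complex of vector bundles of equal rank. Indeed $H^{>0}(G)=0$ for $k\gg0$, and a torsion-free sheaf on a smooth surface has homological dimension at most one. The determinant of this complex is a section of
\[
\det R\Gamma(G)^{-1}\otimes\bigotimes_{w\in W}\det(G\otimes^L\cO_w),
\]
and it has no zero on $\mathfrak F$ by \eqref{e:interp}. A power of this line bundle descends to $\cU$. On the generic fibre it is numerically a positive multiple of the bundle $\mathcal L_0$ of \cite[Theorem 8.1.11]{HL} for the $k$-th twist of $v$. That theorem says that $\mathcal L_0$ is ample on the fibres of the determinant map for $k\gg0$. This proves (1).

\emph{Step 3: transport along double curves.} Say that a homomorphism $G_p\to G_q$ over $\mathfrak F$ \emph{extends} if it extends to a neighbourhood of $\mathfrak F$. This property is preserved by linear combinations, products and inverses. By \eqref{e:interp}, for $w\in W$ and an auxiliary point $q$, the map
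\[
I_{q,w}\colon G_w\hookrightarrow H^0(G)\to G_q
\]
extends. Let $C$ be a double curve with triple points $p,p'$, and choose $q\in C\setminus W$. A section in the image of $G_p$ has $\delta_C$ prescribed zeros on $C$. Its restriction to $C$ is therefore a flat section times a fixed section of $\nu|_C$. So $I_{q,p}$ is parallel transport, up to a non-zero constant. The same holds for $I_{q,p'}$, and hence transport from $p$ to $p'$ extends.

\emph{Step 4: the matrices of a handle.} We use the notation of Lemma \ref{l:handle}. Let $p$ and $p'$ be the nodes of $D$ on the side $y=0$, lying over $[0:0:1]$ and $[1:0:0]$. View sections of $E\otimes\xi$ as sections of $E'(3)$ which vanish at the coordinate points. They are determined by their values at the six nodes of $D$, since $H^0(E)=0$ and $\xi$ has degree one on the sides. Consider
\[
\tau(u)=-xz\,\sX u,\qquad \tau'(u)=xz\,\sZ u .
\]
On $y=0$ they equal $xz^2s_y(u)$ and $x^2z\,s_y(u)$. The first vanishes at all nodes other than $p$, and the second at all nodes other than $p'$. Indeed $\sX u$ vanishes at $[1:0:0]$, $\sZ u$ vanishes at $[0:0:1]$, and $xz$ vanishes doubly at $[0:1:0]$. So, up to constants, $\tau$ and $\tau'$ are the restrictions to $V$ of the sections which \eqref{e:interp} attaches to $G_p\simeq U$ and $G_{p'}\simeq U$.

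Eliminating $\sY$ from $x\sX+y\sY+z\sZ=0$ gives $\sZ(z-yB^{-1})=-\sX(x-yAB^{-1})$ in $E'$. In the chart $z=1$ we get
\begin{equation}\label{e:jet}
\tau'(u)\equiv\tau\big(xu+y(x-A)B^{-1}u\big)\pmod{y^2}.
\end{equation}
For $c\in\C^*$, let $Z_c\subset V$ be the subscheme $\{x=c,\ y^2=0\}$. It is a limit of pairs of smooth points of $S_0$. So after a finite base change it extends to a subscheme $\mathscr Z_c\subset\cS$, finite and flat over $T$. Lift $1,y$ to a basis of $\cO_{\mathscr Z_c}$ over $\cO_T$.

Near $\mathfrak F$, the sections attached to $G_p$ form a frame of $G|_{\mathscr Z_c}$. Express the sections attached to $G_{p'}$ in this frame, and take the coefficient of $y$. By \eqref{e:jet} and Step 3, the endomorphism $(c-A)B^{-1}$ of $G_p$ extends. Using two values of $c$, we see that $B^{-1}$ and $AB^{-1}$ extend. So $A$ and $B$ extend.

\emph{Step 5: conclusion.} By Steps 3 and 4 and the proof of Proposition \ref{p:equiv}, the monodromy along every loop extends, and so does its trace. Since $\mathfrak F$ is the full preimage of $\MB$ and the map to $\cM$ is closed, the extended trace descends to a neighbourhood of $\MB$. The traces generate $\cO(\MB)$.
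\end{proof}

\section{Minimal models with a prescribed stratum}\label{s:mmp}

A $k$-canonical form on a variety is \textbf{logarithmic} if it has a pole of order at most $k$ along every divisor on every birational model. This property is preserved by generically finite pull-back.

\begin{lemma}\label{l:twist}
Let $M$ be $\MB$, or $\MB^d(g,\SL_n)$ with $\gcd(n,d)=1$. Let $\Omega_0$ be the top power of the Goldman form. If $f\in\cO(M)$, and both $\Omega_0^{\otimes k}$ and $f\Omega_0^{\otimes k}$ are logarithmic for some $k>0$, then $f$ is constant.
\end{lemma}
\begin{proof}
For general $\rho$ the matrix $A_1$ lies in a unique maximal torus. A one-parameter subgroup $\gamma$ of this torus gives a curve
\[
\C^*\to M,\qquad s\mapsto(A_1,B_1\gamma(s),A_2,B_2,\dots).
\]
For each conjugacy class of $\gamma$, these curves sweep out a dense subset of $M$. If they are not constant, a general one belongs to a family $Z\times\C^*\to M$ which is dominant and generically finite, with $Z$ smooth. Our two forms pull back to regular logarithmic forms on $Z\times\C^*$, since $M$ has canonical singularities. Any such form is the product of a form on $Z$ with $(ds/s)^{\otimes k}$. So $f$ is constant along the curves.

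It follows that $f$ is invariant under the Dehn twist $B_1\mapsto B_1A_1$. The mapping class group of the punctured surface preserves $\Omega_0$, and is generated by the conjugates of this twist. So it fixes $f$.

Let $K$ be $\mathrm U(n)/\mu_n$, respectively $\mathrm{SU}(n)/\mu_n$. The quotient of the unitary locus of $M$ by $\mu_n^{2g}$ is a union of components of the $K$-character variety of the closed surface. The mapping class group acts ergodically on each of them \cite{PX}. Hence the symmetric functions of the $\mu_n^{2g}$-translates of $f$ are locally constant there, and $f$ takes finitely many values on the unitary locus. This locus is Zariski dense, so $f$ is constant.
\end{proof}

\begin{remark}[Relation to other work II]
Lemma \ref{l:twist} also follows from the existence of a dlt logCY compactification, proved in \cite[Theorem 1.2]{HSb}. The argument above keeps our construction independent of that result.
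\end{remark}

\begin{prop}\label{p:crit}
Let $\cU\to T$ be flat and quasi-projective, and projective over $T\setminus0$. Suppose that $\cU$ is $\Q$-factorial, that the fibres are integral of dimension $r$ with canonical singularities, and that $M=\cU_0$ is affine. Let $\Omega$ generate $\omega_{\cU/T}$. Assume that
\begin{enumerate}
\item[(a)] $\int_{\cU_t}|\Omega|^2\asymp|\log|t||^r$;
\item[(b)] $M\subset\cU$ satisfies both conclusions of Proposition \ref{p:extend};
\item[(c)] $M$ and $\Omega_0=\Omega|_M$ satisfy the conclusion of Lemma \ref{l:twist}.
\end{enumerate}
Then $\cU$ is open in a maximal good minimal dlt degeneration $\cX$ with the following property. If $\Delta$ is the closure of $M$, then $M$ is the complement in $\Delta$ of the other components of $\cX_0$, and $(\Delta,\Diff^*_\Delta(\cX_{0,\red}))$ is a dlt logCY compactification of $M$.
\end{prop}
\begin{proof}
\emph{Step 1: the poles of $\Omega$.} Take a log resolution of a projective model of $\cU$, with special fibre $\sum m_iY_i$. Let $\alpha_i-1$ be the order of $\Omega\wedge dt/t$ along $Y_i$. This form has no horizontal poles, as the fibres are canonical. Set $\kappa=\min\alpha_i/m_i$, and let $l+1$ be the largest number of components which attain this minimum and have a common point. Integration in polar coordinates, as in \cite{BJ}, gives
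\[
\int_{\cU_t}|\Omega|^2\asymp|t|^{2\kappa}|\log|t||^{l}.
\]
By (a), $\kappa=0$ and $l=r$.

\emph{Step 2: a dlt model.} Extend generators of $\cO(M)$ to rational functions $f_1,\dots,f_s$ on $\cU$, regular near $M$. Let $\cP$ be the sum of their polar divisors and a large multiple of $\Theta$. After shrinking $T$, it is horizontal, disjoint from $M$, and ample over $T\setminus0$. We also write $\cP$ for its closure in any model. By inversion of adjunction, $(\cU,M+\varepsilon\cP)$ is plt for small rational $\varepsilon>0$.

Choose a normal projective model in which the complement of $\cU$ is the support of a Cartier divisor. Make it $\Q$-factorial and take a dlt modification, as in the proof of \cite[Lemma 4.3.1]{MMS}. Neither step changes the $\Q$-factorial plt open subset $\cU$. We obtain a $\Q$-factorial model $\cY\supset\cU$ such that $(\cY,\cY_{0,\red}+\varepsilon\cP)$ is dlt.

\emph{Step 3: two runs of the MMP.} By Step 1, $K_\cY+\cY_{0,\red}\sim\sum\alpha_iY_i$ is effective, with support disjoint from $\cU$. Contract this divisor by \ref{p:models}. For $\varepsilon$ small, the steps are also negative for $K_\cY+\cY_{0,\red}+\varepsilon\cP$, so this pair remains dlt.

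On the resulting model $K+\cY_{0,\red}\sim0$. Run the MMP with scaling for $K+\cY_{0,\red}+\varepsilon\cP$ over $T$. Subtracting a small multiple of the fibre makes the pair klt, and its boundary is big over $T$. By \cite{BCHM} the MMP ends with a model $\cX$ on which $\cP$ is semiample over $T$. The contracted curves lie in $\cP$ and over $0$, so $\cU$ is again unchanged.

Thus $(\cX,\cX_{0,\red}+\varepsilon\cP)$ is dlt, and $\Omega\wedge dt/t$ has divisor $-\cX_{0,\red}$. So $\cX$ is a good minimal dlt degeneration. It is maximal because $l=r$ and dual complexes are crepant birational invariants \cite[Proposition 11]{dFKX}.

\emph{Step 4: $\cP$ does not meet $\Delta$.} Write $\partial=\Diff^*_\Delta(\cX_{0,\red})$. By adjunction, $(\Delta,\partial)$ is dlt, $(\Delta,\partial+\varepsilon\cP|_\Delta)$ is lc, and $\operatorname{div}(\Omega_0)=-\partial$. Let $f\in H^0(\Delta,j\cP|_\Delta)$. It is a regular function on $M$. For a divisor $Y$ over $\Delta$, with log discrepancy $\alpha(Y)\geq0$ for $(\Delta,\partial)$, we have
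\[
\ord_Y\Omega_0=\alpha(Y)-1,\qquad \ord_Yf\geq-j\ord_Y(\cP|_\Delta)\geq-\frac j\varepsilon\,\alpha(Y).
\]
So $\Omega_0^{\otimes k}$ and $f\Omega_0^{\otimes k}$ are logarithmic for $k\geq j/\varepsilon$, and $f$ is constant by (c). Since $\cP|_\Delta$ is effective and semiample, it is zero.

\emph{Step 5: the stratum.} Let $\Delta^\circ\supset M$ be the complement in $\Delta$ of the other components. The poles of the $f_i$ lie in $\cP$ and in those components. By Step 4 and normality, the $f_i$ are regular along $\Delta^\circ$. They define a morphism $\Delta^\circ\to M$ which is the identity on the dense open subset $M$. Hence $\Delta^\circ=M$.

The intersections of $\Delta$ with the other components have coefficient one in $\partial$. No component of $\partial$ meets $M$, since $\Omega_0$ generates $\omega_M$. So $\partial$ is the reduced divisor $\Delta\setminus M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
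Proposition \ref{p:crit} applies by Propositions \ref{p:flat}, \ref{p:form}, \ref{p:extend} and Lemma \ref{l:twist}. This gives $\cX$ and (2). Part (1) follows from \eqref{e:v} and \ref{p:k3}, and (3) from Proposition \ref{p:form}.

For the last assertion, apply \ref{p:models} to
\[
K_\cX+\cX_{0,\red}-\varepsilon\Delta\sim_\Q\varepsilon(\cX_0-\Delta).
\]
The MMP contracts every component except $\Delta$, and does not change $\cU$. The new special fibre is an irreducible, generically reduced Cartier divisor on a normal variety, so it is integral.
\end{proof}

\section{Cusps of $\mathrm{K3}^{[m]}$-type}\label{s:cusps}

\begin{pt}\label{p:markman}
We recall Markman's classification \cite[\S2]{Mar}. If $X$ is of $\mathrm{K3}^{[m]}$-type, then $H^2(X,\Z)$ is the orthogonal complement of a primitive vector $v$ in the Mukai lattice, canonically up to isometry. For a moduli space of sheaves this is the identification of \ref{p:k3}. Let $\ell\in v^\perp$ be primitive and isotropic, of divisibility $n$. Then $n^2$ divides $m-1$. The saturation of $\Z v+\Z\ell$ has a basis $c,\ell$ with
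\[
v=nc+b\ell,\qquad\gcd(n,b)=1 .
\]
The integer $n$ and the class $\pm b\in(\Z/n)^\times$ are complete invariants of $\ell$ under parallel transport.
\end{pt}

\begin{proof}[Proof of Theorem \ref{B}]
For a maximal degeneration, the logarithm of the monodromy on $H^2$ has non-zero square \cite{KLSV}, and $\ell$ spans the image of this square. Consider the degeneration of Theorem \ref{A} with $\gcd(n,d)=1$. The Mukai map commutes with monodromy, so $\ell=(0,e,0)$. By Lemma \ref{l:pic} and \eqref{e:v},
\[
v=nc+d\ell,\qquad c=\Big(1,\ \frac{c_1(H)-de}{n},\ a+1-g\Big),
\]
and $c$ is integral. As $c$ has rank one and $e$ is primitive, $\Z c+\Z\ell$ is saturated. The dual of $v^\perp$ is the Mukai lattice modulo $v$, and there $\ell$ is $n$ times a primitive vector. So the invariants of $\ell$ are $n$ and $\pm d$. The relation $n^2(g-1)=m-1$ determines $g\geq2$, and we conclude by \ref{p:markman}.
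\end{proof}

\section{A degeneration of Kummer type to $\MB^d(2,\SL_n)$}\label{s:kummer}

Let $g=2$, $n\geq2$ and $\gcd(n,d)=1$, so that $m=n^2+1$. We now obtain the surface of genus two by adding one handle to a torus.

\begin{pt}
We use Mumford's construction \cite{Mum}. Triangulate $\mathbb R^2$ by the lattice edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. The cone over this triangulation defines a toric scheme over $\C[[t]]$, whose special fibre is an infinite union of del Pezzo surfaces of degree six. The quadratic form $x_1^2-x_1x_2+x_2^2$, with bilinear form $b_0$, defines a line bundle of degree one on all double curves.

Let $Y=N\Z^2$ with $N\geq 3$, with basis $y_1,y_2$, and let $\varphi\colon Y\to(\C^*)^2$ be a homomorphism. Let $y\in Y$ act by $t^y\varphi(y)$, and take the formal quotient. Its special fibre $S_0$ is $d$-semistable, with dual complex the torus $\Gamma=\mathbb R^2/Y$.

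The elements of $\Lambda$ are given by piecewise linear functions with periodic bends. So $\Lambda_\Q/\Xi_\Q$ is the space of symmetric bilinear forms $b$. The period of the line bundle attached to $b$ is, up to inversion, the commutator of the lifts of $y_1$ and $y_2$ to it. This commutator is
\[
\varphi(y_1)^{\,b(y_2,\cdot)}\,\varphi(y_2)^{-b(y_1,\cdot)} .
\]
Choose $\varphi$ very general subject to $\psi(\xi)=\zeta$, where $\xi$ corresponds to $b_0$. Then $\ker\psi\subset\Xi_\Q\oplus\Q\xi$, and the $n$-th power of our line bundle descends to an ample bundle $H$. After algebraisation and Artin approximation we obtain a semistable family of abelian surfaces $\cS\to T$. Lemma \ref{l:pic} holds for it, with the same proof.
\end{pt}

\begin{proof}[Proof of Theorem \ref{C}]
\emph{Step 1: the moduli space.} Choose one handle in $\Gamma$. The arguments of \S\ref{s:sheaves} apply, with $2-g$ replaced by $\chi(\Gamma)-1=-1$ in \eqref{e:hilb}. The Mukai vector $v=(n,c_1(H),n(a-1))$ is primitive, and $v^2=2n^2\geq8$. Twisting $\rho$ by a character of $\pi_1(\Gamma)$, we can arrange that $\det F(\rho)=H_0$, so the flatness argument of Proposition \ref{p:flat} applies as well.

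We obtain a smooth family $\cU\to T$ with special fibre $\MB$. As before, it has a relative symplectic form $\sigma$ extending a multiple of the Goldman form. Proposition \ref{p:extend} holds, with $\Theta$ ample on the fibres of the determinant map.

By \cite{Yos}, the Albanese variety of $\cU_t$ is $S_t\times\widehat S_t$. The Albanese map is an isotrivial fibration whose fibre $K_t$ is of generalised Kummer type, and the Mukai map is an isometry $v^\perp\simeq H^2(K_t,\Z)$. As in Proposition \ref{p:form},
\begin{equation}\label{e:kummer}
\int_{K_t}|\sigma^{m-2}|^2\asymp|\log|t||^{2(m-2)} .
\end{equation}

\emph{Step 2: the Albanese map.} After an \'etale base change, choose a section of $\cU$ as base point. The Albanese map extends to a morphism $\beta$ from $\cU$ to the N\'eron model. It sends $\MB$ to the identity component $(\C^*)^4$ of the special fibre. Let $\vartheta$ be an invariant relative $4$-form without zeros on the N\'eron model. Then
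\[
\beta^*\vartheta\wedge\sigma^{m-2}=h(t)\,\sigma^m
\]
for a regular function $h$ on $T$. The $L^2$-norm of the left side on $\cU_t$ is bounded below, by Fubini's theorem and \eqref{e:kummer}. The squared norm of $\sigma^m$ is a polynomial in the periods of $\eta$ and their conjugates, so it grows at most like a power of $|\log|t||$. Hence $h(0)\neq0$. So $\beta$ is smooth, and $\sigma^{m-2}$ is a volume form on its fibres.

\emph{Step 3: the special fibre.} The fibres of $\det\colon\MB\to(\C^*)^4$ are isomorphic to $M=\MB^d(2,\SL_n)$. This variety is connected and simply connected. Indeed, its Dolbeault model contains as a dense open subset the cotangent bundle of the moduli space of stable bundles with fixed determinant, which is simply connected \cite{AB}. So $M$ has no non-constant units, and $\beta$ is constant on the fibres of $\det$. Comparing dimensions, each non-empty fibre of $\beta|_{\MB}$ is a disjoint union of copies of $M$.

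Take the preimage under $\beta$ of the zero section, and remove all but one of these copies from its special fibre. The result is smooth over $T$, with special fibre $M$ and other fibres $K_t$. With the form $\sigma^{m-2}$ it satisfies the hypotheses of Proposition \ref{p:crit}: (a) is \eqref{e:kummer}, (b) follows by restriction from $\cU$, and (c) is Lemma \ref{l:twist}.
\end{proof}

\end{document}
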